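\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\alg}{\mathrm{alg}}

\title[Small cancellation and the Baum-Connes conjecture]{Expanders, small cancellation, and the reformulated Baum-Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Baum-Guentner-Willett reformulation of the Baum-Connes conjecture for every graphical $C'(1/6)$ group $G$, with coefficients in any algebra over $\ell^\infty(G)$. No sparsity or girth condition is imposed on the relators. For Osajda's groups this turns the counterexamples of Higson, Lafforgue and Skandalis into confirming examples. We also show that, for every countable group, the reformulated conjecture is a special case of the original one. It repairs some counterexample precisely when the group is not $K$-exact, and so in particular whenever the group weakly contains an expander.
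\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable discrete group. The Baum-Connes conjecture with coefficients predicts that the assembly map
\begin{equation}\label{old}
K_*^{top}(G;A)\to K_*(A\rtimes_\red G)
\end{equation}
is bijective for each $G$-$C^*$-algebra $A$. If so, then $G$ is \emph{$K$-exact}: the functor $A\mapsto K_*(A\rtimes_\red G)$ is half exact. Higson, Lafforgue and Skandalis \cite[Section 7]{HLS} showed that when an expander embeds weakly in $G$, half exactness fails for the extension
\begin{equation}\label{hls}
0\to c_0(\N\times G)\to \ell^\infty(\N,c_0(G))\to \frac{\ell^\infty(\N,c_0(G))}{c_0(\N\times G)}\to 0.
\end{equation}
Groups of this kind were found by Gromov \cite{Gro,AD}. Osajda \cite{Os} later used graphical small cancellation to build groups containing expanders isometrically.

Baum, Guentner and Willett \cite{BGW} responded by introducing the minimal exact and Morita compatible crossed product $\rtimes_\E$, and by reformulating the conjecture in terms of the map
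\begin{equation}\label{new}
K_*^{top}(G;A)\to K_*(A\rtimes_\E G).
\end{equation}
The two conjectures agree for exact groups and for a-T-menable groups. The main theorem in favor of the new one is \cite[Corollary 7.10]{BGW}: if an expander of large girth embeds coarsely in $G$, then there is a commutative algebra for which the map in line \eqref{new} is bijective and the map in line \eqref{old} is not. This algebra consists of functions living near the expander, and the proof, which builds on \cite{OY,WY,CWY,FW}, uses only the geometry of the expander. The algebras in line \eqref{hls} involve the geometry of the whole group, and they were left open \cite[Section 8.5, Question (viii)]{BGW}. So was the case of weak embeddings \cite[Section 8.4]{BGW}.

Since then, Buss, Echterhoff and Willett have developed descent in $KK$-theory for such crossed products \cite{BEW1}, and have described the minimal exact crossed product \cite{BEW2}. A counterexample to the original conjecture with trivial coefficients has been announced \cite{OAI}. Alekseev and Finn-Sell \cite{AF} have proved that the map in line \eqref{old} is injective for lacunary hyperbolic groups, and that it is bijective for $A=\mathbb C$ and certain sufficiently sparse graphical presentations containing expanders.

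In this paper we improve the theorem of Baum, Guentner and Willett in two directions. First, for Osajda's groups we replace their one algebra by a large class of algebras. Call a $G$-$C^*$-algebra $A$ \emph{coarse} if there is an equivariant unital positive map from $\ell^\infty(G)$ to the center of the multiplier algebra of $A$.

\begin{theorem}\label{main}
Let $G$ be defined by a graphical $C'(1/6)$ presentation on finitely many generators. The defining graph may have infinitely many components, and these may be infinite. Then the assembly map
\[
K_*^{top}(G;A)\to K_*(A\rtimes_\tau G)
\]
is an isomorphism for every coarse $G$-$C^*$-algebra $A$ and every exact and Morita compatible crossed product $\tau$. It is injective for every $G$-$C^*$-algebra $A$.
\end{theorem}

\begin{corollary}\label{maincor}
For such a group, the reformulated conjecture holds with coefficients in each of the three algebras in line \eqref{hls}. If $G$ contains a weakly embedded expander, then the original conjecture fails for at least one of them.
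\end{corollary}

This answers Question (viii) for Osajda's groups, which are the groups on which the examples in \cite{BGW} rest. Taking $A=\ell^\infty(G,\K)$ and $\tau=\max$ in Theorem \ref{main} gives the maximal coarse Baum-Connes conjecture \cite{GWY,STY} for all these groups.

Second, we remove both the large girth and the coarse embedding hypotheses, and determine exactly which groups admit an example separating the two conjectures.

\begin{theorem}\label{compare}
Let $G$ be any countable group.
\begin{enumerate}[(i)]
\item For every separable $G$-$C^*$-algebra $A$ there is a separable $G$-$C^*$-algebra $A^\sharp$ such that the map in line \eqref{new} for $A$ is isomorphic to the map in line \eqref{old} for $A^\sharp$.
\item If $G$ is $K$-exact, then $K_*(A\rtimes_\E G)\to K_*(A\rtimes_\red G)$ is an isomorphism for every $A$.
\item If $G$ is not $K$-exact, then there is a separable $G$-$C^*$-algebra for which the map in line \eqref{new} is bijective and the map in line \eqref{old} is not surjective. If $G$ contains a weakly embedded expander, this algebra can be taken commutative.
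\end{enumerate}
In particular, the original conjecture with coefficients holds for $G$ if and only if the reformulated one holds and $G$ is $K$-exact.
\end{theorem}

We do not prove surjectivity in Theorem \ref{main} for arbitrary coefficients, and that theorem does not cover Gromov's random groups. These limitations are discussed in Section \ref{last}.

\subsection*{Outline of the paper}
Section \ref{functors} expresses $\rtimes_\E$ through reduced crossed products, and Section \ref{comparing} deduces Theorem \ref{compare}. In Section \ref{proving} we prove the conjecture for actions that become a-T-menable when lifted to a sequence of groups approximating $G$. Section \ref{graphical} contains the main geometric step: each finitely presented approximation $\Gamma$ of a graphical group $G$ carries a conditionally negative definite kernel that is comparable to its word metric and invariant under the kernel of $\Gamma\to G$. Section \ref{last} collects some remarks and questions.

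\section{Crossed product functors}\label{functors}

All groups are countable and discrete, and we shorten `$G$-$C^*$-algebra' to `$G$-algebra'. We write $SA=C_0((0,1),A)$. We write $\K_G$ for the compact operators on a countably infinite multiple $(H,\Lambda)$ of the regular representation.

Following \cite{BGW}, a \emph{crossed product} $\tau$ is a functorial completion of $A\rtimes_\alg G$ lying between the maximal and reduced completions. It is \emph{exact} if it preserves short exact sequences. It is \emph{Morita compatible} if the untwisting isomorphism
\begin{equation}\label{untwist}
(A\otimes\K_G)\rtimes_{\max}G\cong(A\rtimes_{\max}G)\otimes\K_G,\qquad g\mapsto g\otimes\Lambda_g,
\end{equation}
descends to the $\tau$-completions. The $\tau$-assembly map is the maximal assembly map followed by the map induced by the quotient homomorphism. We say that the \emph{$\tau$-conjecture holds for $A$} if this map is bijective.

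We shall use the following known facts.
\begin{enumerate}[(a)]
\item If $\tau$ is exact, then it commutes with suspension. The functors $K_*^{top}(G;\cdot)$ and $K_*(\cdot\rtimes_\tau G)$ are then homotopy invariant and have six-term exact sequences \cite[Lemma 4.3 and Section 2]{BGW}.
\item If $\tau$ is also Morita compatible, then assembly is a natural transformation of functors on the equivariant $E$-theory category \cite[Section 4]{BGW}. So, for separable algebras, the $\tau$-conjecture passes to retracts in $KK^G$ and to equivariantly Morita equivalent algebras.
\item The functor $K_*^{top}(G;\cdot)$ commutes with direct limits \cite[Proposition 7.1]{CE}. On a non-separable algebra it is the direct limit over the separable invariant subalgebras.
\item All crossed products agree on a proper $G$-algebra, and the assembly map for such an algebra is bijective \cite{CEM}.
\end{enumerate}

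\begin{definition}
A crossed product $\tau$ is \emph{half exact} if, for every invariant ideal $J$ of a $G$-algebra $B$, the kernel of $B\rtimes_\tau G\to(B/J)\rtimes_\tau G$ is the closure of $J\rtimes_\alg G$.
\end{definition}

Part (i) of the next lemma, its method of proof, and the crossed product $\sigma$ below are due to Buss, Echterhoff and Willett \cite[Sections 2 and 3]{BEW2}. An erratum reports gaps in parts of that paper, so we include the short proofs for discrete groups. We do not use the assertion made there that $\sigma$ is Morita compatible.

\begin{lemma}\label{nets}
Let $\tau$ be a half exact crossed product.
\begin{enumerate}[(i)]
\item The crossed product $\tau$ is exact.
\item If $A$ is the directed union of invariant $C^*$-subalgebras $A_i$, then $A\rtimes_\tau G=\varinjlim A_i\rtimes_\tau G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $I$ be an invariant ideal in $A$. We must show that $I\rtimes_\tau G\to A\rtimes_\tau G$ is injective. Take a faithful non-degenerate representation $\pi\rtimes u$ of $I\rtimes_\tau G$, and let $\bar\pi$ be the extension of $\pi$ to $A$. It is enough to show that $\bar\pi\rtimes u$ is continuous for the $\tau$-norm.

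Let $(e_i)$ be an approximate unit for $I$. Let $B$ be the $G$-algebra of bounded nets $(b_i)$ in $I$ such that $\pi(b_i)$ converges $*$-strongly to an element of $\bar\pi(A)$. The limit is an equivariant $*$-homomorphism $L\colon B\to\bar\pi(A)$, and the nets $(e_iae_i)$ show that it is onto. On $B\rtimes_\alg G$, the representation $L\rtimes u$ is the pointwise strong limit of the $\tau$-continuous representations $(\pi\circ\mathrm{ev}_i)\rtimes u$. It is therefore $\tau$-continuous, and by half exactness it factors through $\bar\pi(A)\rtimes_\tau G$. Composing with $A\rtimes_\tau G\to\bar\pi(A)\rtimes_\tau G$ proves (i).

For (ii), let $B$ be the algebra of bounded nets $(a_i)\in\prod A_i$ that converge in norm in $A$. The limit maps $B$ onto $A$; let $J$ be its kernel. The $C^*$-seminorm $x\mapsto\limsup_i\|\mathrm{ev}_i(x)\|_{A_i\rtimes_\tau G}$ on $B\rtimes_\tau G$ vanishes on $J\rtimes_\alg G$, so it is dominated by the norm of the image in $A\rtimes_\tau G$. Applying this to eventually constant nets gives $\lim_i\|x\|_{A_i\rtimes_\tau G}\leq\|x\|_{A\rtimes_\tau G}$ for $x\in A\rtimes_\alg G$. Functoriality gives the reverse inequality.
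\end{proof}

An equivariant surjection $\pi\colon C\to B$ with kernel $J$ defines a norm $\|\cdot\|_\pi$ on $B\rtimes_\alg G$, namely that of $(C\rtimes_\red G)/(J\rtimes_\red G)$. Set $\|x\|_\sigma=\sup_\pi\|x\|_\pi$.

\begin{lemma}\label{sigma}
The norms $\|\cdot\|_\sigma$ define the smallest exact crossed product. For each $B$ there is a surjection $\pi\colon C\to B$ with $\|\cdot\|_\sigma=\|\cdot\|_\pi$, and $C$ can be taken separable if $B$ is.
\end{lemma}

\begin{proof}
The identity map of $B$ gives the reduced norm. If $\tau$ is exact, then $B\rtimes_\tau G=(C\rtimes_\tau G)/(J\rtimes_\tau G)$, so $\|\cdot\|_\pi\leq\|\cdot\|_\tau$. Pulling surjections back along an equivariant $*$-homomorphism shows that $\sigma$ is a functor.

If one surjection onto $B$ factors through another, then the first defines the larger norm. The supremum is therefore attained by the fiber product over $B$ of a large enough set of surjections. It is still attained on any invariant subalgebra that maps onto $B$, which gives the separable case.

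Finally, let $\rho\colon B\to B/I$ be a quotient map, and let $\pi$ attain the supremum for $B$. The quotient of $B\rtimes_\sigma G$ by the closure of $I\rtimes_\alg G$ has the norm $\|\cdot\|_{\rho\circ\pi}$, which is at most the $\sigma$-norm for $B/I$. So $\sigma$ is half exact, and Lemma \ref{nets} shows that it is exact.
\end{proof}

\begin{proposition}\label{stable}
For every $G$-algebra $A$ we have
\[
(A\otimes\K_G)\rtimes_\E G=(A\otimes\K_G)\rtimes_\sigma G.
\]
\end{proposition}

\begin{proof}
The isomorphism in line \eqref{untwist} carries the kernel of the map onto $(A\otimes\K_G)\rtimes_\sigma G$ to $I_A\otimes\K_G$, for a unique ideal $I_A$ of $A\rtimes_{\max}G$. Put $A\rtimes_\nu G=(A\rtimes_{\max}G)/I_A$. Untwisting is natural and descends to reduced crossed products, so $\nu$ is a crossed product. It is exact because $\sigma$ is. Since $\sigma\leq\E$ and $\E$ is Morita compatible, we have $\nu\leq\E$.

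The representations $\Lambda\otimes\Lambda$ and $\Lambda$ are unitarily equivalent. A unitary equivalence identifies $A\otimes\K_G\otimes\K_G$ with $A\otimes\K_G$ equivariantly, and identifies untwisting twice with untwisting once. So untwisting twice carries the kernel of the map onto $(A\otimes\K_G\otimes\K_G)\rtimes_\sigma G$ to $I_A\otimes\K_G\otimes\K_G$. Hence line \eqref{untwist} carries $I_{A\otimes\K_G}$ to $I_A\otimes\K_G$, which says that $\nu$ is Morita compatible. Minimality of $\E$ now gives $\nu=\E$.
\end{proof}

\section{Comparing the two conjectures}\label{comparing}

The mapping cone of an equivariant $*$-homomorphism $\phi\colon B\to B'$ is
\[
C_\phi=\{(b,f)\in B\oplus C_0((0,1],B')\mid f(1)=\phi(b)\}.
\]
The algebra $C_\phi\rtimes_\red G$ is the mapping cone of $\phi\rtimes_\red G$. Indeed, it is a subalgebra of that cone which contains $S(B'\rtimes_\red G)$ and maps onto $B\rtimes_\red G$.

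Given an extension $0\to J\to C\to B\to 0$ of $G$-algebras, let $M$ be the mapping cone of $J\to C$. There is a canonical surjection $\kappa\colon M\to SB$, whose kernel $C_0((0,1],J)$ is equivariantly contractible. By fact (a), $\kappa$ induces isomorphisms on $K_*^{top}(G;\cdot)$ and on $K_*(\cdot\rtimes_\E G)$. On reduced crossed products it factors as
\begin{equation}\label{factor}
M\rtimes_\red G\longrightarrow S\Big(\frac{C\rtimes_\red G}{J\rtimes_\red G}\Big)\longrightarrow S(B\rtimes_\red G).
\end{equation}
The first arrow is onto with contractible kernel $C_0((0,1],J\rtimes_\red G)$, so it is an isomorphism on $K$-theory.

\begin{proof}[Proof of Theorem \ref{compare}]
For (i), put $B=SA\otimes\K_G$. By Lemma \ref{sigma} and Proposition \ref{stable}, there is an extension as above, with $C$ separable, for which the middle term in line \eqref{factor} is $SB\rtimes_\E G$. Let $A^\sharp=M$. We obtain isomorphisms
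\[
K_*^{top}(G;A^\sharp)\cong K_*^{top}(G;SB),\qquad K_*(A^\sharp\rtimes_\red G)\cong K_*(SB\rtimes_\E G).
\]
Both are induced by $\kappa$, so they intertwine the assembly maps by naturality of maximal assembly. As $SB=S^2A\otimes\K_G$ is isomorphic to $A$ in equivariant $E$-theory, (i) follows from fact (b).

For (ii), Lemma \ref{nets} lets us assume that $A$ is separable, and we keep the same extension. If $G$ is $K$-exact, then $K_*(\cdot\rtimes_\red G)$ is half exact and homotopy invariant, so it has six-term exact sequences. The composition in line \eqref{factor} is then an isomorphism on $K$-theory. So is the second arrow, which is the map $SB\rtimes_\E G\to SB\rtimes_\red G$. Untwisting and Bott periodicity give the statement for $A$.

For (iii) we use mapping cones in the manner of \cite{HLS}. Choose an extension for which half exactness fails. We may take it separable. Indeed, a class in $K_*(C\rtimes_\red G)$ that witnesses the failure comes from a separable invariant subalgebra $C'$, and after enlarging $C'$ it vanishes over the image of $C'$ in $B$. It cannot come from $J\cap C'$.

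For this extension the second arrow in line \eqref{factor} is not an isomorphism on $K$-theory, since otherwise half exactness would hold. So $\kappa\rtimes_\red G$ is not one either. The algebra $Z=C_\kappa$ therefore satisfies
\[
K_*^{top}(G;Z)=K_*(Z\rtimes_\E G)=0,\qquad K_*(Z\rtimes_\red G)\neq0.
\]
If $G$ contains a weakly embedded expander, we start from the extension in line \eqref{hls}. Then $C$, and hence $Z$, is commutative.

The last sentence of the theorem follows from (ii), as the original conjecture implies $K$-exactness.
\end{proof}

\section{Proving the conjecture}\label{proving}

In this section $\Gamma_1\to\Gamma_2\to\cdots$ is a sequence of surjections of countable groups with direct limit $G$. We write $q_r\colon\Gamma_r\to G$ for the canonical map and $N_r$ for its kernel. Every $G$-space or $G$-algebra is a $\Gamma_r$-space or $\Gamma_r$-algebra through $q_r$.

Recall that a real kernel $k$ on a set is \emph{conditionally negative definite} if it is symmetric, vanishes on the diagonal, and satisfies $\sum t_it_jk(x_i,x_j)\leq0$ whenever $\sum t_i=0$. The following is the compact case of \cite[Definition 6.1]{BGW}.

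\begin{definition}
A right action of a group $\Gamma$ on a compact space $Y$ is \emph{a-T-menable} if there is a continuous proper function $h\colon Y\times\Gamma\to[0,\infty)$ such that, for each $y\in Y$, the kernel $(a,b)\mapsto h(ya,a^{-1}b)$ on $\Gamma$ is conditionally negative definite.
\end{definition}

A \emph{$Y\rtimes G$-algebra} is a $G$-algebra with an equivariant unital $*$-homomorphism from $C(Y)$ to the center of its multiplier algebra. In contrast to \cite[Theorem 6.2]{BGW}, the next theorem does not ask that $G$ itself act a-T-menably. For the maximal crossed product, the passage to a limit of groups goes back to Bartels, Echterhoff and L\"uck \cite{BEL}.

\begin{theorem}\label{limit}
Let $Y$ be a compact metrizable $G$-space on which every $\Gamma_r$ acts a-T-menably, and let $\tau$ be an exact and Morita compatible crossed product for $G$. Then the $\tau$-conjecture holds for every $Y\rtimes G$-algebra $A$.
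\end{theorem}

\begin{proof}
The algebra $A$ is the directed union of its separable invariant subalgebras that are stable under $C(Y)$. By fact (c) and Lemma \ref{nets}, we may assume that $A$ is separable.

We apply Tu's theorem \cite[Th\'eor\`eme 1.1 and Proposition 3.8]{Tu} to the a-T-menable groupoid $Y\rtimes\Gamma_r$. It says that the identity of $C(Y)$ factors, in $Y\rtimes\Gamma_r$-equivariant $KK$-theory, through a proper algebra. Tensor this factorization with $A$ over $C(Y)$, as in \cite{LG}, and forget the $C(Y)$-structure. We find that $A$ is a retract in $KK^{\Gamma_r}$ of a proper $\Gamma_r$-algebra $P_r$.

For a $\Gamma_r$-algebra $B$, define
\[
\Phi_r(B)=(B\otimes c_0(G))\rtimes_{\max}\Gamma_r,
\]
where $\Gamma_r$ acts diagonally, by left translation on $c_0(G)$. Right translation on $c_0(G)$ makes $\Phi_r(B)$ a $G$-algebra. The functor $\Phi_r$ preserves homotopies, split exact sequences and equivariant Morita equivalences. By the universal property of equivariant $KK$-theory \cite{Th}, it induces a functor $KK^{\Gamma_r}\to KK^G$.

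Suppose that $P_r$ is an algebra over the proper $\Gamma_r$-space $Z$. Then $\Phi_r(P_r)$ is an algebra over $(Z\times G)/\Gamma_r\cong Z/N_r$, and this is a proper $G$-space. So $\Phi_r(A)$ is a retract in $KK^G$ of a proper $G$-algebra. By facts (b) and (d), the $\tau$-conjecture holds for $\Phi_r(A)$.

The maps $\Gamma_r\to\Gamma_{r+1}$ induce equivariant surjections $\Phi_r(A)\to\Phi_{r+1}(A)$. By the universal property of the maximal crossed product, their direct limit is
\[
D=(A\otimes c_0(G))\rtimes_{\max}G\cong A\otimes\K(\ell^2(G)).
\]
The isomorphism here is induced by the automorphism of $c_0(G,A)$ that sends $f$ to $x\mapsto x^{-1}\cdot f(x)$. It carries right translation to the diagonal action on $A\otimes\K(\ell^2(G))$ given by the right regular representation. Thus $D$ is equivariantly Morita equivalent to $A$.

Write $\Phi_r(A)=\Phi_1(A)/I_r$ and $D=\Phi_1(A)/I$, so that $I$ is the closure of $\bigcup I_r$. Inside $\Phi_1(A)\rtimes_\tau G$, the ideal $I\rtimes_\tau G$ is the closure of the union of the ideals $I_r\rtimes_\tau G$. Exactness of $\tau$ therefore gives
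\[
D\rtimes_\tau G=\varinjlim\,\Phi_r(A)\rtimes_\tau G.
\]
By fact (c) and continuity of $K$-theory, the $\tau$-conjecture holds for $D$. By fact (b), it holds for $A$.
\end{proof}

To produce the space $Y$, we use an equivariant form of the passage from coarse embeddings to a-T-menable groupoids in \cite{STY}.

\begin{proposition}\label{space}
Suppose that each $\Gamma_r$ is finitely generated, with left-invariant word metric $d_r$. Suppose also that it carries a conditionally negative definite kernel $k_r$ such that, for some constant $M_r$,
\begin{equation}\label{kernel}
d_r\leq k_r\leq M_rd_r\quad\text{and}\quad k_r(nx,ny)=k_r(x,y)\ \text{ for all } n\in N_r.
\end{equation}
Let $\tau$ be exact and Morita compatible. Then the $\tau$-assembly map for $G$ is bijective for all coarse $G$-algebras, and injective for all $G$-algebras.
\end{proposition}

\begin{proof}
For $\gamma\in\Gamma_r$, define a function $\psi_{r,\gamma}$ on $G$ by
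\[
\psi_{r,\gamma}(q_r(x))=k_r(x^{-1},x^{-1}\gamma).
\]
By line \eqref{kernel} it is well defined, with values between $d_r(e,\gamma)$ and $M_rd_r(e,\gamma)$. Let $V$ be the separable unital $C^*$-subalgebra of $\ell^\infty(G)$ generated by the left translates of all these functions. Let $Y$ be its state space, with the right action $(yg)(f)=y(g\cdot f)$.

The function $h(y,\gamma)=y(\psi_{r,\gamma})$ on $Y\times\Gamma_r$ is continuous and proper. Moreover, $h(ya,a^{-1}b)$ is the value of the state $y$ on the function
\[
q_r(x)\mapsto k_r(x^{-1}a,x^{-1}b).
\]
Since $y$ is positive, this is conditionally negative definite in $(a,b)$. So Theorem \ref{limit} applies to $Y$.

Let $A$ be coarse, let $C(\Omega)$ be the center of its multiplier algebra, and let $\phi\colon\ell^\infty(G)\to C(\Omega)$ be equivariant, unital and positive. Then $\omega\mapsto\mathrm{ev}_\omega\circ\phi|_V$ is a continuous equivariant map $\Omega\to Y$. So $A$ is a $Y\rtimes G$-algebra, which proves the first assertion.

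For the second we use Higson's argument \cite{Hi}. Since $Y$ is compact, convex and metrizable and the action is affine, the inclusion $A\to A\otimes C(Y)$ induces an isomorphism on $K_*^{top}(G;\cdot)$ for every $A$. The assembly map for $A\otimes C(Y)$ is bijective, so by naturality the one for $A$ is injective.
\end{proof}

\section{Examples coming from graphical small cancellation}\label{graphical}

We follow the conventions of \cite{Gru}. Let $\Theta$ be a countable graph whose edges are oriented and labeled by a finite alphabet, in such a way that the labeling map to the bouquet of circles is an immersion. The group $G(\Theta)$ is generated by the alphabet, with the labels of the closed paths in $\Theta$ as relations. By a \emph{circuit} we mean a non-trivial simple closed path.

\begin{definition}
A \emph{piece} is a reduced path in $\Theta$ whose label is also read along a different path in $\Theta$. The graph $\Theta$ satisfies \emph{$C'(1/6)$} if $|w|<|\gamma|/6$ whenever a piece $w$ is a subpath of a circuit $\gamma$.
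\end{definition}

Osajda's groups \cite{Os} are of this form. Fix such a graph $\Theta$, and put $G=G(\Theta)$.

We may delete the edges that lie on no circuit. If a letter $s$ then labels no edge, we add a new letter $t$ and a new component consisting of a circuit labeled $st^{-1}$. Neither step changes the group or violates the $C'(1/6)$ condition. Now choose finite subgraphs $\Theta_1\subseteq\Theta_2\subseteq\cdots$ that exhaust the edges of $\Theta$, each of them a union of circuits using every letter. Each $\Theta_r$ satisfies $C'(1/6)$, and $G$ is the direct limit of the groups $\Gamma_r=G(\Theta_r)$. Let $X_r$ be the Cayley graph of $\Gamma_r$.

A non-trivial subpath of a piece is a piece. Hence the reduced form of a concatenation of at most $n$ pieces is again a concatenation of at most $n$ pieces. A non-trivial reduced closed path has a circuit as a subpath, and a circuit is not a concatenation of six or fewer pieces. Therefore:
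\begin{equation}\label{six}
\text{a closed path made of at most six pieces is null-homotopic in $\Theta$.}
\end{equation}

Fix $m$. A \emph{relator} of $X_m$ is the image of a label-preserving map from a component of $\Theta_m$ to $X_m$. The relators cover $X_m$, and coning them off gives a simply connected $C(6)$ graphical complex. For such complexes, Osajda and Prytu{\l}a \cite[Sections 6 and 7]{OP} prove the following.
\begin{enumerate}[(R1)]
\item The maps defining the relators are embeddings.
\item Two distinct relators are disjoint or meet in a tree.
\item Finitely many pairwise intersecting relators have a common vertex.
\item The nerve of the cover by relators is a systolic complex.
\end{enumerate}
We use (R1) to identify each relator with a component of $\Theta_m$. A reduced path in the intersection of two distinct relators is then a piece.

The nerve is locally finite. A theorem of Chepoi \cite{Che} (see also \cite{CO}) says that breadth-first search dismantles the $1$-skeleton of a locally finite systolic complex. Explicitly, there is an enumeration $R_0,R_1,\dots$ of the relators with the following property.
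\begin{enumerate}[(R5)]
\item[(R5)] For each $i\geq1$ there is $j<i$ such that $R_j$ meets $R_i$, and $R_j$ also meets every $R_k$ with $k<i$ that meets $R_i$.
\end{enumerate}
Orderings of relators are used in a similar way to prove the Cohen-Lyndon property; see \cite{ADu}. What we need is the metric estimate in the next lemma.

\begin{lemma}\label{entry}
For $i\geq1$, the graph $E_i=R_i\cap(R_0\cup\dots\cup R_{i-1})$ is a tree. Suppose that $w$ is a simple path in $R_i$ with distinct endpoints $u,v\in E_i$, and that no edge or interior vertex of $w$ lies in $E_i$. Then $d_{E_i}(u,v)\leq|w|-1$.
\end{lemma}

\begin{proof}
Take $j$ as in (R5), and put $P=R_i\cap R_j$. By (R2), (R3) and (R5), the graph $E_i$ is a union of trees $R_i\cap R_k$, each of which meets the tree $P$. So any two vertices of $E_i$ are joined in $E_i$ by a concatenation of at most three pieces. Moreover, a fixed vertex of $P$ is joined to each vertex $v$ of $E_i$ by a path $w_v$ in $E_i$ made of at most two pieces.

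The fundamental group of $E_i$ is generated by the loops $w_uew_v^{-1}$, where $e$ is an edge of $E_i$ from $u$ to $v$. Each of these is made of at most five pieces. By line \eqref{six} it is null-homotopic in the graph $R_i$, and hence in the subgraph $E_i$. Thus $E_i$ is a tree.

The geodesic from $u$ to $v$ in $E_i$ is made of at most three pieces. Together with $w$ it forms a circuit, of which it takes up less than half. It is therefore strictly shorter than $w$.
\end{proof}

Put $E_0=\varnothing$. For a graph $X$, let $C_1(X)$ be the space of finitely supported real $1$-chains with the $\ell^1$-norm. A \emph{cycle} is a chain $z$ with $\partial z=0$.

\begin{lemma}\label{retract}
Let $\ell\geq2$, and let $W$ be a connected subgraph of $R_i$ with at most $\ell$ edges. There is a linear map $\rho\colon C_1(W)\to C_1(W\cap E_i)$ that vanishes on cycles, fixes every edge of $W\cap E_i$, and satisfies $\|\rho(e)\|\leq1-1/\ell$ for every other edge $e$ of $W$.
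\end{lemma}

\begin{proof}
If $W$ misses $E_i$, take $\rho=0$. Otherwise, put $\theta=1-1/\ell$. Metrize the vertex set of $W\cup E_i$ by giving length $1$ to the edges of $E_i$ and length $\theta$ to the other edges.

A shortest path between two vertices of $E_i$ consists of edges of $E_i$ and of paths $w$ in $W$ as in Lemma \ref{entry}. For such a path $|w|\leq\ell$, and so $|w|-1\leq\theta|w|$. By that lemma, the inclusion of the vertices of $E_i$ in the metric tree $|E_i|$ is $1$-Lipschitz for the new metric. Pairwise intersecting closed balls in a finite metric tree have a common point. We can therefore extend this inclusion, one vertex at a time, to a $1$-Lipschitz map $f$ from all the vertices of $W\cup E_i$ to $|E_i|$.

For an edge $e$ of $W$ from $u$ to $v$, regard the geodesic from $f(u)$ to $f(v)$ as a chain in $C_1(E_i)$, giving fractional coefficients to partly traversed edges. Its norm is the distance from $f(u)$ to $f(v)$. Since $E_i$ is a tree, these chains sum to zero along any closed path. Define $\rho(e)$ by discarding from this chain the edges that are not in $W$.
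\end{proof}

The point of the next proposition is that its bound does not depend on $m$.

\begin{proposition}\label{flow}
Let $r\leq m$, and let $\ell\geq2$ be an upper bound for the number of edges of $\Theta_r$. There is a linear map $c\colon C_1(X_r)\to C_1(X_r)$ such that:
\begin{enumerate}[(i)]
\item $c$ is equivariant for the kernel of $\Gamma_r\to\Gamma_m$;
\item $\partial c(e)=\partial e$ and $\|c(e)\|\leq2\ell^2$ for every edge $e$;
\item $c$ vanishes on cycles.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p\colon X_r\to X_m$ be the covering map. Its deck group is the kernel in (i). Each relator $R_i$ of $X_m$ is a copy of a component of $\Theta_m$. Call the subgraphs of $R_i$ that correspond to components of $\Theta_r$ its \emph{small parts}. The small parts of $R_i$ are pairwise disjoint.

The labels of closed paths in $\Theta_r$ are trivial in $\Gamma_r$. So the preimage under $p$ of a small part $W$ is a disjoint union of \emph{sheets}, each of which $p$ identifies with $W$. Every label-preserving map from a component of $\Theta_r$ to $X_m$ extends to the component of $\Theta_m$ containing it. Hence every relator of $X_r$ is a sheet over a small part of some $R_i$. The cycles in the relators of $X_r$ span all cycles of $X_r$, so it is enough to arrange (iii) on each sheet.

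We define $c$ on the edges over $R_0\cup\dots\cup R_i$ by induction on $i$, preserving (i) and (ii). At step $i$, the edges over $R_i$ on which $c$ is already defined are exactly those over $E_i$. If $e$ is a new edge that lies over no small part of $R_i$, put $c(e)=e$.

Now let $W$ be a small part of $R_i$, and let $\rho$ be given by Lemma \ref{retract}. Choose a spanning tree of $W$. Let $t\colon C_1(W)\to C_1(W)$ send each edge to the path in this tree with the same endpoints. Then $t$ vanishes on cycles, $\partial t=\partial$, and $\|t\|\leq\ell$. Transport $\rho$ and $t$ to each sheet over $W$. For an edge $e$ of the sheet, set
\begin{equation}\label{recursion}
c(e)=c(\rho(e))+t(e-\rho(e)).
\end{equation}
The right hand side makes sense because $\rho(e)$ lies over $E_i$. If $e$ itself lies over $E_i$, then $\rho(e)=e$, and the formula returns the value already assigned. So line \eqref{recursion} holds for all chains in the sheet. As $\rho$ and $t$ vanish on cycles, $c$ vanishes on the cycles of the sheet.

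Deck transformations permute the sheets compatibly with their identifications with $W$, so (i) is preserved. We also have
\[
\partial c(e)=\partial\rho(e)+\partial(e-\rho(e))=\partial e.
\]
Finally, for a new edge $e$,
\[
\|c(e)\|\leq\Big(1-\frac1\ell\Big)2\ell^2+2\ell=2\ell^2.
\]
This completes the induction. Every edge of $X_r$ lies over some $R_i$, so $c$ is defined everywhere.
\end{proof}

\begin{theorem}\label{geometry}
Each $\Gamma_r$ carries a conditionally negative definite kernel satisfying line \eqref{kernel}.
\end{theorem}

\begin{proof}
Fix $r$. For $m\geq r$, take $c$ as in Proposition \ref{flow}. For $x\in\Gamma_r$, let $F(x)$ be the image under $c$ of any path in $X_r$ from the identity to $x$. By (iii) this does not depend on the path. Put
\[
k^{(m)}(x,y)=\|F(y)-F(x)\|.
\]
This kernel is conditionally negative definite, since the metric of an $\ell^1$-space is.

The chain $F(y)-F(x)$ is the image under $c$ of any path from $x$ to $y$. So $k^{(m)}$ is invariant under the kernel of $\Gamma_r\to\Gamma_m$, and $k^{(m)}\leq2\ell^2d_r$. The same chain has boundary $y-x$. Pairing it with the coboundary of the $1$-Lipschitz function $d_r(x,\cdot)$ gives $d_r(x,y)\leq k^{(m)}(x,y)$.

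These bounds do not depend on $m$, so a subsequence of $(k^{(m)})$ converges pointwise. The limit is conditionally negative definite and obeys the same bounds. It is $N_r$-invariant, because $N_r$ is the increasing union of the kernels of the maps $\Gamma_r\to\Gamma_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{maincor}]
The theorem follows from Theorem \ref{geometry} and Proposition \ref{space}. Pointwise multiplication by $\ell^\infty(G)$ makes each algebra in line \eqref{hls} coarse, so the reformulated conjecture holds for all three. If the original conjecture held for all three, the resulting sequence of $K$-groups of reduced crossed products would be exact in the middle. By \cite[Section 7]{HLS}, this is false when an expander embeds weakly in $G$.
\end{proof}

\section{Concluding remarks and questions}\label{last}

\subsection{The role of the approximating groups}
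A group containing an expander has no coarse embedding into Hilbert space, so Theorem \ref{geometry} cannot hold for $G$ itself. In $\Gamma_r$ the long relators are unwrapped into trees, and this removes the obstruction. Without $N_r$-invariance, such kernels are known to exist on all hyperbolic groups; compare \cite{Ga}. It is the invariance that allows us to return to $G$. The return then uses exactness of $\tau$, in the last paragraph of the proof of Theorem \ref{limit}, and this is the step that fails for the reduced crossed product.

\subsection{Other coarse algebras}
The class of coarse algebras is closed under invariant ideals, quotients, and tensor products with arbitrary $G$-algebras. It contains the non-separable algebra of functions supported near an expander, for which the reformulated conjecture was expected to hold in \cite[Remark 7.11]{BGW}. Theorem \ref{main} confirms that expectation for graphical groups.

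\subsection{Further questions}
\begin{enumerate}[(i)]
\item Does every graphical $C'(1/6)$ group satisfy the reformulated conjecture with all coefficients? By the proof of Proposition \ref{space}, this is equivalent to injectivity of
\[
K_*(A\rtimes_\E G)\to K_*((A\otimes C(Y))\rtimes_\E G)
\]
for all $A$. We have not been able to prove it. Some of these groups are infinite and have property (T) \cite{OW}, so Theorem \ref{main} becomes false for $\tau=\max$ if the word `coarse' is removed. A proof would thus have to distinguish $\rtimes_\E$ from $\rtimes_{\max}$.
\item Do the random groups of \cite{Gro,AD} have approximations satisfying line \eqref{kernel}? Theorem \ref{compare} applies to these groups, but we do not know whether the reformulated conjecture holds for them with the coefficients in line \eqref{hls}.
\end{enumerate}

\end{document}
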